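\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\sO}{\mathcal O}
\newcommand{\sE}{\mathcal E}
\newcommand{\sH}{\mathcal H}
\newcommand{\sI}{\mathcal I}
\newcommand{\sU}{\mathcal U}
\DeclareMathOperator{\cork}{cork}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}

\begin{document}

\title{Extensions of Brill--Noether general canonical curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Wahl map of every Brill--Noether general curve of genus $g\ge 11$, $g\ne 12$, has corank at most one. This answers a question of Ciliberto, Dedieu and Sernesi. As a consequence, such a curve lies on at most one K3 surface.

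Along the way we extend the genus bound of Fano and Iskovskikh to Fano threefolds with canonical Gorenstein singularities and a Brill--Noether general curve section.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this note is Question 2.14 of \cite{CDS}, also recorded in the survey \cite{Lo}: is there a Brill--Noether general curve $C$ of genus $g\ge 11$, $g\neq 12$, whose Wahl map
$$\Phi_C\colon \textstyle\bigwedge^2H^0(C,K_C)\to H^0(C,3K_C),\qquad s\wedge t\mapsto s\,dt-t\,ds,$$
has corank larger than one? Here \emph{Brill--Noether general} means that every $g^r_d$ on $C$ satisfies $(r+1)(g-d+r)\le g$, that is,
\begin{equation}\label{BN}
d\ \ge\ r+\frac{rg}{r+1}.
\end{equation}
Genus $12$ has to be left out, since the general curve section of a prime Fano threefold of degree $22$ has corank two \cite{CLM}.

Corank at least two implies that the canonical curve extends to a threefold $V$ which is not a cone. As pointed out in \cite{CDS}, there are two obstacles to ruling out $V$: Fano threefolds with canonical Gorenstein singularities are not classified, and $V$ may have worse singularities. We get around the first by induction on $g$. Projection from a general tangent space of $V$ lowers the genus by four, and we show that it preserves Brill--Noether generality. Four genera remain, and they are excluded by looking at quadrics and the relations among them. For the second obstacle we use the minimal model program.

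The answer is given by Theorem \ref{main}: \medskip

{\it If $C$ is Brill--Noether general of genus $g\ge 11$, $g\ne12$, then $\cork\Phi_C\le 1$. Apart from the cone, the canonical model of $C$ has at most one extension to a surface.} \medskip

For curves on K3 surfaces we deduce Corollary \ref{torelli}: \medskip

{\it If such a curve lies on two K3 surfaces, then they are isomorphic by an isomorphism which is the identity on the curve.} \medskip

Corank one was known for general curves on general prime K3 surfaces \cite{CLM}, for curves of genus $g>37$ and Clifford index at least three on K3 surfaces \cite[2.10]{CDS}, as a consequence of Prokhorov's degree bound \cite{Pr}, and for general du Val curves of odd genus \cite{AB}. Recovering a K3 surface from a curve on it is Mukai's program \cite{Mu96,ABS14}. Feyzbakhsh \cite{Fe} carried it out for Picard rank one, where she obtains an explicit reconstruction. We obtain only uniqueness, but for arbitrary Picard rank. The bound $g\le 10$ or $g=12$ is due to Fano and Iskovskikh for smooth prime Fano threefolds \cite{IP}, and Mukai \cite{Mu02} states it for indecomposable ones with canonical Gorenstein singularities. Our proof does not use these bounds.

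Section \ref{ext} collects what we need about extensions, and Section \ref{nodal} deals with nodal K3 surfaces. Sections \ref{can} and \ref{noncan} treat threefolds with canonical and with non-canonical singularities. In Section \ref{pairs} we deduce the main result and its consequences for pairs $(S,C)$. \medskip

We work over $\mathbb C$, and refer to \cite{KM} for standard results of birational geometry.

\section{Extensions}\label{ext}

Brill--Noether generality is an open condition. A Brill--Noether general curve of genus $g\ge 7$ has Clifford index at least $3$, and for $g\ge 11$ it carries neither a $g^1_6$ nor a $g^2_9$. The following result builds on \cite{Wa} and \cite{ABS17}.

\begin{thm}[{\cite[2.1--2.3]{CDS}}]\label{cds}
Let $C\subset\PP^{g-1}$ be a canonical curve of genus $g\ge 11$ and Clifford index at least $3$.
\begin{enumerate}[$1)$]
\item The surfaces in $\PP^g$ other than cones with hyperplane section $C$, up to projectivities fixing $C$ pointwise, correspond bijectively to the lines in $(\coker\Phi_C)^*$.
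\item If $\cork\Phi_C\ge2$, then $C$ is a linear section of a normal arithmetically Gorenstein threefold $V\subset\PP^{g+1}$ with $\omega_V=\sO_V(-1)$ which is not a cone.
\end{enumerate}
\end{thm}

\begin{lem}\label{planes}
Let $V\subset\PP^{g+1}$ be a normal threefold whose general curve section is a canonical curve. If $V$ is swept out by planes, then $V$ is a cone.
\end{lem}

\begin{proof}
A general hyperplane section is the birational image of a scroll $\PP(\mathcal G)$ over its curve section $C$. There is an extension $0\to\sO_C\to\mathcal G\to K_C\to0$ in which all sections of $K_C$ lift. Its class in $H^0(2K_C)^*$ therefore annihilates the image of $S^2H^0(K_C)$, and vanishes by Noether's theorem. So the hyperplane section is a cone.

By Bertini's theorem its vertex lies in the singular locus of $V$, which has dimension at most one. Hence some point $v$ is the vertex for a $g$-dimensional family of hyperplanes, that is, for the general hyperplane through $v$. Then $V$ is a cone with vertex $v$.
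\end{proof}

We write $I_k(X)$ for the space of forms of degree $k$ vanishing on $X$.

\begin{prop}\label{seven}
Let $V\subset\PP^8$ be an arithmetically Cohen--Macaulay threefold having a Brill--Noether general canonical curve $C$ of genus $7$ as a linear section. If $V$ contains a Veronese surface $E\subset\PP^5$, then the restriction map $I_2(V)\to I_2(E\subset\PP^5)$ is not surjective.
\end{prop}

\begin{proof}
By Mukai \cite{Mu95}, $C$ is a transversal linear section of the spinor tenfold $\Sigma\subset\PP^{15}$. The ten quadrics of $\Sigma$ satisfy a nondegenerate quadratic relation $\rho$, and the map to the twisted conormal bundle gives the tautological sequence
$$0\to\sU\to I_2(\Sigma)\otimes\sO_\Sigma\to\mathcal N^*_\Sigma(2)=\sU^*\to0 .$$
By Bott's theorem no twist of $\sU$ has intermediate cohomology, $h^0(\sU)=0$ and $h^0(\sU(1))=16$. Hence $h^0(C,\sU(1)|_C)=16$. So the kernel of
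$$I_2(C)\otimes H^0(\sO_C(1))\to H^0(\mathcal N_C^*(3))$$
consists precisely of the $70-54=16$ linear syzygies of $C$. Since $I_2(C)$ generates $I_3(C)$, no nonzero cubic is singular along $C$.

This property and the relation $\rho$ both lift from a hyperplane section $X\cap\{x=0\}$ to $X$, where $X$ is first a surface section of $V$ through $C$ and then $V$. Indeed, a cubic singular along $X$ is $x$ times a quadric singular along $X$, hence zero. If $q_1,\dots,q_{10}$ are the lifted quadrics, then $\rho(q_1,\dots,q_{10})$ is $x$ times a cubic singular along $X$, hence zero.

Thus $I_2(V)$ maps $\PP^8$ to a smooth quadric in $\PP^9$. The six quadrics of $E$ are the $2\times2$ minors of a generic symmetric $3\times3$ matrix, so they are algebraically independent. If the restriction map were surjective, the smooth quadric would contain a linear $\PP^5$. This is impossible.
\end{proof}

\section{Nodal K3 surfaces}\label{nodal}

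Let $H$ be a nef and big divisor on a smooth K3 surface $S$, with $H^2=2g-2$. Following Mukai \cite{Mu02}, $(S,H)$ is called Brill--Noether general if $h^0(A)h^0(B)\le g$ whenever $H=A+B$ with $A,B$ effective and nonzero. We use the results of Saint-Donat \cite{SD} on linear systems freely.

\begin{thm}[{Shatova \cite{Sh}}]\label{shatova}
If $(S,H)$ is Brill--Noether general, then $|H|$ is base point free and all its smooth members are Brill--Noether general. Conversely, if $|H|$ contains a smooth Brill--Noether general curve, then $(S,H)$ is Brill--Noether general.
\end{thm}

Recall that $\chi(A)=A^2/2+2$. For $r=A^2/2+1$ and $d=H\cdot A$ we have $\chi(A)=r+1$ and $\chi(H-A)=g-d+r$. Hence on a Brill--Noether general surface, \eqref{BN} holds for every class $A$ with $r\ge0$ and $0<d<2g-2$.

\begin{lem}\label{numerical}
If $(S,H)$ is not Brill--Noether general, then $H=A+B$ with $A,B$ effective and nonzero, $\chi(A),\chi(B)\ge2$ and $\chi(A)\chi(B)>g$.
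\end{lem}

\begin{proof}
If some elliptic curve $F$ has $H\cdot F\le (g+1)/2$, take $A=F$. So assume $H\cdot F\ge(g+2)/2$ for all elliptic curves. Then $|H|$ is base point free. Thus in a decomposition with $h^0(A)h^0(B)>g$ both factors are at most $g$, and so at least $2$.

The moving part of a complete linear system either satisfies $h^0=\chi$, or is a multiple $kF$, $k\ge2$, of an elliptic pencil. For reasons of degree the second case cannot occur for both $A$ and $B$. After moving the fixed part of $A$ into $B$ we may therefore assume $h^0(A)=\chi(A)$.

Let $B_0$ be the moving part of $B$. We use the identity $\chi(G)-\chi(H-G)=H\cdot G-g+1$. If $B_0=kF$ with $k\ge2$, then
$$k+1\ge\chi(B)\ge 2+k(g+2)/2-g+1\ge k+3,$$
which is absurd. So $\chi(B_0)=h^0(B)\ge\chi(B)$. Since $H\cdot B_0\le H\cdot B$, the identity gives $\chi(H-B_0)\ge\chi(A)$. Hence $H=(H-B_0)+B_0$ is as required.
\end{proof}

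For the rest of this section, $(S,H)$ is Brill--Noether general and $e\subset S$ is a smooth rational curve with $H\cdot e=0$. If $A\cdot e=\alpha$, then
\begin{equation}\label{shift}
\chi(A+ie)=\chi(A)+\lfloor\alpha^2/4\rfloor\qquad\text{for } i=\lfloor\alpha/2\rfloor \text{ and } i=\lceil\alpha/2\rceil .
\end{equation}

\begin{prop}\label{inherit}
If $k\ge2$ and $H-ke$ is nef and big, then $(S,H-ke)$ is Brill--Noether general of genus $g-k^2$.
\end{prop}

\begin{proof}
Otherwise write $H-ke=A+B$ as in Lemma \ref{numerical}. Put $\alpha=A\cdot e$ and $\beta=B\cdot e$, so that $\alpha+\beta=2k$. The classes $A'=A+\lceil\alpha/2\rceil e$ and $B'=B+\lfloor\beta/2\rfloor e$ add up to $H$, and have positive $H$-degree by the Hodge index theorem. With $x=\lfloor\alpha^2/4\rfloor$ and $y=\lfloor\beta^2/4\rfloor$, formula \eqref{shift} gives
$$\chi(A')\chi(B')>g-k^2+2x+2y+xy .$$
We have $2x+2y\ge k^2$ unless $\alpha=\beta=k$ is odd. In that case $2x+2y=k^2-1$ and $xy>0$. So $\chi(A')\chi(B')>g$, a contradiction.
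\end{proof}

From now on we abbreviate
$$L=H-2e,\qquad M=H-3e,\qquad N=H-4e .$$

\begin{prop}\label{MN}
Assume that $g\ge11$, that $L$ is nef, and that $S$ contains no smooth rational curve $\Gamma$ with $\Gamma\cdot e=1$ and $\Gamma\cdot H=2$. Then
\begin{enumerate}[$1)$]
\item $M$ is nef and big, so that $(S,M)$ is Brill--Noether general of genus $g-9$;
\item $h^0(N)=\max(g-15,0)$;
\item for $g=13$, no $4$-dimensional subspace of $H^0(M)$ vanishes on a divisor of degree $2$ on $e$, and no $3$-dimensional subspace vanishes on a divisor of degree $4$ on $e$.
\end{enumerate}
\end{prop}

\begin{proof}
We first note that for any class $\Delta$,
\begin{equation}\label{root}
\Delta^2=-2,\quad \Delta\cdot e\ge2,\quad 0<H\cdot\Delta<2g-2\quad\Longrightarrow\quad M\cdot\Delta>0 .
\end{equation}
Indeed, put $m=\Delta\cdot e$ and $r=\lfloor m^2/4\rfloor$. Applying \eqref{BN} to $\Delta+\lfloor m/2\rfloor e$ gives $H\cdot\Delta\ge r+11r/(r+1)$. This exceeds $3m$: for $2\le m\le 6$ by inspection, and for $m\ge7$ because it exceeds $r+10>3m$.

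$1)$ We have $M^2=2g-20>0$ and $h^0(M)\ge3$. A curve $\Gamma$ with $M\cdot\Gamma<0$ is a smooth rational fixed component of $|M|$. Since $L$ is nef, $\Gamma\cdot e\ge1$ and $H\cdot\Gamma>0$. Since $M-\Gamma$ moves, $H\cdot\Gamma<2g-2$. So \eqref{root} forces $\Gamma\cdot e=1$. Then $H\cdot\Gamma=2$, which we excluded.

$2)$ We have $\chi(N)=g-15$ and $h^2(N)=0$. It suffices to show that an effective divisor in $|N|$ is numerically connected, since then $h^1(N)=0$.

Suppose $N=N_1+N_2$ with $N_i$ effective and nonzero and $N_1\cdot N_2\le0$. Put $\alpha=N_1\cdot e$ and $\beta=N_2\cdot e$, with $\alpha\le\beta$ and $\alpha+\beta=8$. The nef and big divisor $M=N_1+N_2+e$ is numerically connected, so $\alpha\ge1$. From $M\cdot N_i\ge0$ we get $N_1^2\ge-\alpha$ and $N_2^2\ge-\beta$. The divisors $A=N_1+\lceil\alpha/2\rceil e$ and $B=N_2+\lfloor\beta/2\rfloor e$ add up to $H$, and satisfy the following bounds.
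$$\begin{array}{c|cccc}
(\alpha,\beta)&(1,7)&(2,6)&(3,5)&(4,4)\\ \hline
\chi(A)\ge&2&2&3&4\\
\chi(B)\ge&11&8&6&4\\
A\cdot B\le&4&6&8&8
\end{array}$$
In each case $\chi(A)\chi(B)-g=(\chi(A)-1)(\chi(B)-1)+2-A\cdot B$ is positive, a contradiction.

$3)$ By $1)$, the map $\varphi_M$ is the minimal resolution of a complete intersection $S'\subset\PP^4$ of a quadric and a cubic, with rational double points. Suppose a fibre contains a subscheme of length $2$ of $e$. Then this fibre is a fundamental cycle $\Delta$, with $\Delta^2=-2$, $M\cdot\Delta=0$ and $\Delta\cdot e\ge2$. As $M-\Delta$ moves, this contradicts \eqref{root}. This proves the first assertion, and shows that $\varphi_M$ embeds $e$.

If the second assertion fails, then some line meets $\varphi_M(e)$ in length at least $4$, and so lies on $S'$. Let $|P|$ be the moving part of the net of hyperplanes through this line. It is complete, hence base point free. Therefore
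$$h^0(P)=3,\qquad P\cdot e\le2,\qquad M\cdot P\le5,\qquad H\cdot P\le 5+3P\cdot e .$$
If $P=2F$ with $F$ elliptic, then $F$ has $r=1$ and $d\le5$. Otherwise $P^2=2$. If $P\cdot e\le1$, then $P$ has $r=2$ and $d\le8$. If $P\cdot e=2$, then $P+e$ has $r=3$ and $d\le11$. All three cases violate \eqref{BN}.
\end{proof}

\section{Extensions with canonical singularities}\label{can}

Multiple projections from a general point are a classical tool for smooth Fano threefolds of Picard rank one, see Takeuchi \cite{Ta}. Section \ref{nodal} allows us to use them without any knowledge of the class group.

\begin{thm}\label{fano}
Let $V$ be a projective threefold with canonical Gorenstein singularities such that $H=-K_V$ is ample and base point free, and let $H^3=2g-2$. If two members of $|H|$ intersect in a smooth Brill--Noether general curve, then $g\le10$ or $g=12$.
\end{thm}

\begin{proof}
By Kawamata--Viehweg vanishing the anticanonical ring is Cohen--Macaulay, and it reduces to the canonical ring of the curve. So for $g\ge7$ the theorems of Noether and Petri show that $H$ embeds $V$ in $\PP^{g+1}$, with ideal generated by quadrics. Let $V$ be a counterexample of least genus, and let $p\in V$ be a general point.

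\smallskip
\emph{The tangent section.} On a resolution of $V$, a line or conic through $p$ is a free rational curve. Its anticanonical degree is at most its $H$-degree, because $V$ is canonical. Hence no line and only finitely many conics pass through $p$.

Let $V'$ be the blow-up of $V$ at $p$, with exceptional plane $E$. On $V'$ we put
$$L=H-2E=-K_{V'},\qquad M=H-3E,\qquad N=H-4E.$$
A base point of $|L|$, on $E$ or off $E$, would give a line through $p$ contained in all quadrics of $V$. So $|L|$ is base point free, and $L^3=2g-10>0$. A general $\bar S\in|L|$ is a K3 surface with rational double points. It meets $E$ in a smooth conic $e$ and contains none of the conics through $p$. Let $S$ be its minimal resolution.

The image of $\bar S$ in $V$ is a general tangent hyperplane section, and it has finitely many singular points. So the dual variety of $V$ is a hypersurface, and a general pencil through a general tangent hyperplane is a general pencil of hyperplanes. Thus $S$ contains a general curve section of $V$, and $(S,H)$ is Brill--Noether general. Propositions \ref{inherit} and \ref{MN} apply to $S$.

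\smallskip
\emph{The induction.} The anticanonical model $V_1$ of $V'$ has canonical Gorenstein singularities and a base point free anticanonical system. Its general curve section is a smooth member of $|L|$ on $S$. By Proposition \ref{inherit} and Theorem \ref{shatova} this curve is Brill--Noether general of genus $g-4\ge7$. In particular $|L|$ maps $V'$ birationally onto $V_1\subset\PP^{g-3}$. By minimality $g-4\le10$ or $g-4=12$, so
$$g\in\{11,13,14,16\}.$$

Since $M-L=-E$ and $N-L=-2E$, and $H^1(\sO_{V'}(-E))=0$, restriction to $\bar S$ gives
$$H^0(V',M)\cong H^0(S,M)\cong\mathbb C^{g-8},\qquad h^0(V',N)\le\max(g-15,0).$$
Let $\varphi\colon V'\dashrightarrow Y\subset\PP^{g-9}$ be the map defined by $|M|$, where $Y$ is the closure of its image.

For $g\ge13$, the map $\varphi$ sends $\bar S$ birationally onto a projectively normal K3 surface $S'\subset Y$ with Brill--Noether general curve sections of genus $g-9$. A resolution of $V$ has no holomorphic $2$-forms, so $Y\ne S'$ and $Y$ is a threefold. A quadric containing $S'$ pulls back to the equation of $\bar S$ times a section of $2M-L=N$. Hence
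\begin{equation}\label{quadrics}
\dim I_2(S')/I_2(Y)\le\max(g-15,0).
\end{equation}
We now exclude the four genera.

\smallskip
$g=11$. The kernel of $H^0(V',L)\to H^0(E,\sO(2))$ is $H^0(M)$, so the image has dimension $9-3=6$. Thus $E$ becomes a Veronese surface in $V_1\subset\PP^8$. The quadrics containing its span $\PP^5$ form a space of dimension $24$. Their restrictions to $V'$ form the image of
$$\mu\colon H^0(V',M)\otimes H^0(V',L)\to H^0(V',L+M).$$
On $S$, the base point free net $|M|$ has the Koszul complex
$$0\to\sO_S(-N)\to\sO_S(e)^3\to\sO_S(L)^3\to\sO_S(L+M)\to0,$$
and $H^1(\sO_S(e))=H^2(\sO_S(-N))=0$. So the image of $\mu$ maps onto $H^0(S,L+M)$, which has dimension $17$. It also contains the kernel of this restriction, which is $H^0(M)$ times the equation of $\bar S$. Hence $\mu$ has rank $20$, and exactly $4$ of the $10$ independent quadrics of $V_1$ contain $\PP^5$. So $I_2(V_1)$ maps onto the $6$-dimensional space of quadrics of $E$, contradicting Proposition \ref{seven}.

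\smallskip
$g=14$. The surface $S'\subset\PP^5$ is an intersection of three quadrics. By \eqref{quadrics} they all contain the threefold $Y$, a contradiction.

\smallskip
$g=16$. The ideal of $S'\subset\PP^7$ is generated by ten quadrics, and their syzygies are generated by linear ones \cite{Sch}. By \eqref{quadrics} we can choose a basis with $q_1,\dots,q_9\in I_2(Y)$, and necessarily $q_0\notin I_2(Y)$. In a linear syzygy $\sum l_iq_i=0$, the product $l_0q_0$ vanishes on the irreducible nondegenerate variety $Y$. So $l_0=0$. Then the Koszul syzygy between $q_0$ and $q_1$ is not generated by linear syzygies, a contradiction.

\smallskip
$g=13$. By \eqref{quadrics}, $Y$ is the unique quadric containing $S'\subset\PP^4$. Since $h^0(V',2M)\le h^0(S,2M)=14$, every member of $|2M|$ is the pull-back of a quadric. A cubic containing $S'$ but not $Y$ pulls back to $\bar S+G$ with $G\in|2M-E|$. So $G+E$ is the pull-back of a quadric $Q\ne Y$, and $\bar S-E$ is the difference of the pull-backs of a cubic and a quadric.

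This holds for every general $\bar S$. Hence the ratio of two general sections of $L$ is a rational function on $Y$. As $|L|$ is birational, so is $\varphi$.

The restriction $\Lambda\subset H^0(E,\sO(3))$ of $H^0(M)$ has dimension $5$, because $H^0(N)=0$. It has no base point on $e$, hence no fixed curve, and it is too large to be composed with a pencil. So $\varphi(E)$ is a surface in $Y\cap Q$, of degree at most $4$. As $Y$ is normal and $\varphi$ is birational, $E$ maps birationally onto this surface.

Suppose the general cubic of $\Lambda$ is singular. By Bertini's theorem it is irreducible, with a double point at a fixed point $o$. On the blow-up of $E$ at $o$, the system has self-intersection $5$, so it has a base point. The fibre of the ruling through this base point is contracted by $\Lambda$. Thus a $4$-dimensional subspace of $\Lambda$ vanishes on a line of $E$, and hence on a divisor of degree $2$ on $e$.

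Suppose the general cubic is smooth. The base scheme $\mathfrak b$ is a divisor on it, and the residual series is a $g^3_d$ with $d=9-\deg\mathfrak b\le4$. Hence $\deg\mathfrak b=5$ and $\Lambda=H^0(\sI_{\mathfrak b}(3))$. Let $q$ be a conic containing $\mathfrak b$. It differs from $e$, since $e\cap\mathfrak b=\emptyset$. The $3$-dimensional subspace $q\cdot H^0(\sO_E(1))$ of $\Lambda$ vanishes on a divisor of degree $4$ on $e$.

Both cases contradict Proposition \ref{MN}.
\end{proof}

\section{Extensions with non-canonical singularities}\label{noncan}

We start with curves on surfaces which have an anticanonical pencil. For rational surfaces we use Castelnuovo's method of successive adjunction.

\begin{prop}\label{pencil}
Let $T$ be a smooth projective surface with $h^0(-K_T)\ge2$. Let $C\subset T$ be a smooth Brill--Noether general curve of genus $g\ge11$ which is nef and big. Then $C$ is a section of a fibration of $T$ by rational curves.
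\end{prop}

\begin{proof}
Let $T\to T'$ be a birational morphism to a smooth surface, and let $C'$ be the image of $C$. Then $h^0(-K_{T'})\ge2$. No anticanonical divisor contains $C'$, since $C'$ is nef and $(K_{T'}+C')\cdot C'>0$. So by \eqref{BN},
\begin{equation}\label{anti}
h^0(-K_{T'})\ge r+1\quad\Longrightarrow\quad -K_{T'}\cdot C'\ge r+\frac{rg}{r+1}.
\end{equation}

\emph{Suppose $T$ is rational.} If $K_T+\frac3{10}C$ is not pseudoeffective, then its minimal model program ends with $\PP^2$ or a ruled surface, and gives a $g^2_9$ or a $g^1_6$ on $C$. So this divisor is pseudoeffective, and $C+iK_T$ is big for $i=1,2,3$.

Put $T_0=T$ and $A_0=C$. For $i=1,2,3$ let $T_i$ be obtained from $T_{i-1}$ by contracting $(-1)$-curves orthogonal to $A_{i-1}$ for as long as possible. Let $C_i$ be the image of $C$, and put
$$A_i=A_{i-1}+K_{T_i}=C_i+iK_{T_i},\qquad k_i=-K_{T_i}\cdot A_i .$$
Each $A_i$ is big, and it is nef by the cone theorem. Since $-K_{T_i}$ moves, $k_i\ge1$. By Riemann--Roch and vanishing, $h^0(A_1)=g$ and $h^0(A_i)=k_i+h^0(A_i+K_{T_i})$, where the last term equals $h^0(A_{i+1})$ for $i=1,2$. Hence
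$$g\ge k_1+k_2+k_3 .$$

Riemann--Roch also gives $h^0(-K_{T_i})\ge K_{T_i}^2+1$. So \eqref{anti} with $r=\max(K_{T_1}^2,1)$ yields $k_1\ge g/2$, and therefore $k_2+k_3\le g/2$.

Put $\delta=K_{T_3}^2$ and $d=-K_{T_3}\cdot C_3$. Then $k_2=d-2\delta$ and $k_3=d-3\delta\ge1$, so
$$\delta+2\le 2d-5\delta\le g/2 .$$
If $\delta\le1$, then $d\ge g/2+1$ gives $g\le6$. If $\delta\ge2$, then \eqref{anti} with $r=\delta$ gives
$$g\le\frac{6\delta(\delta+1)}{3\delta-1}<2\delta+4\le g .$$
Both are impossible.

\smallskip
\emph{Suppose $T$ is ruled over a curve of genus $q\ge1$}, with fibre $F$, and assume $n=C\cdot F\ge2$. The multiplicities of the $(-1)$-curves in a reducible fibre add up to at least $2$. So we can contract $T$ to a relatively minimal model $T'$ in such a way that all multiplicities $m_j$ acquired by $C$ are at most $n/2$. Put $k=-K_T\cdot C$. The genus formula on $T'$ gives
\begin{equation}\label{genus}
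2g-2=(n-1)k+2n^2(q-1)+\sum_j m_j(n-m_j).
\end{equation}
By \eqref{anti} we have $k\ge g/2+1$, so $n\le4$.

The base curve has a pencil of degree at most $(q+3)/2$. Pulling it back to $C$ gives $g+2\le n(q+3)$. Together with \eqref{genus} this yields $g\le8,\,11,\,14$ for $n=2,\,3,\,4$ respectively. So $n\ge3$ and $g\le14$, and then \eqref{genus} forces $q=1$. Now $C$ has a $g^1_{2n}$, so $n=4$.

Thus $2g-2-3k$ is a sum of terms equal to $3$ or $4$, where $11\le g\le14$ and $k\ge g/2+1$. The only solution is $g=13$, $k=8$, with all $m_j=0$. So $C\equiv-2K_{T'}+4F$ on $T'$. Choose a divisor $A$ on $T'$ with $A\cdot F=1$ and $j=A^2\in\{3,4\}$. Then $h^0(A)\ge j$ and $A\cdot C=2j+4$. So $C$ carries a $g^2_{10}$ or a $g^3_{12}$, contradicting \eqref{BN}.
\end{proof}

The next proof uses the minimal model program for a threefold with a movable linear system. The method is due to Alexeev \cite{Al}, and the division into cases is that of Mella \cite{Me}; for the last case compare \cite{CF}.

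\begin{thm}\label{cone}
Let $V\subset\PP^{g+1}$ be a normal arithmetically Gorenstein threefold with $\omega_V=\sO_V(-1)$, whose general curve section $C$ is Brill--Noether general of genus $g\ge11$. If $V$ is not a cone, then it has canonical singularities.
\end{thm}

\begin{proof}
Suppose that $V$ is neither a cone nor canonical. Let $W\to V$ be a relative minimal model of a resolution, and let $\sH\subset|H|$ be the pull-back of the system of hyperplanes. By the negativity lemma $K_W+H\sim-D$, where $D\neq0$ is an effective exceptional Weil divisor.

The pair $(W,\sH)$ is terminal, and $K_W+H$ is not pseudoeffective. So the minimal model program for this pair \cite[\S1]{Al} ends with a $\QQ$-factorial terminal pair $(X,\sH)$ and a Mori fibre space $f\colon X\to B$. Keeping the names of the divisors, we have
$$-K_X\sim H+D,$$
and both $H$ and $D$ are $f$-ample.

By \cite[Lemma 1.22]{Al}, the system of a terminal pair has at most isolated base points, and these are smooth points of $X$ and of the general member. In particular $H$ is a nef Cartier divisor, and a general member is smooth and lies in the smooth locus of $X$. Two general members meet in an integral curve $C'$ birational to $C$.

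\smallskip
$1)$ \emph{$\dim B=2$.} Both $H$ and $D$ have degree one on a general fibre. So the fibres map to lines of $V$, and $D$ has a unique horizontal component $D_0$. Let $T$ be the minimal resolution of the normalization of the surface which these lines define in the Grassmannian, and let $\sE$ be the globally generated tautological bundle of rank $2$ on $T$. Write $\pi\colon\PP(\sE)\to T$ for the projection and $\xi$ for the tautological class.

The morphism $\PP(\sE)\to V$ is birational, and $K_{\PP(\sE)}+\xi$ is linearly equivalent to an exceptional divisor with horizontal part $-D_0$. A vertical exceptional divisor lies over a curve which is contracted in the Grassmannian. Hence
$$K_{\PP(\sE)}+\xi\sim-D_0+\pi^*Z,$$
with $Z$ supported on such curves. The section defining $D_0$ gives an exact sequence
$$0\to\sO_T(K_T+c_1(\sE)-Z)\to\sE\to\sI\otimes\sO_T(J)\to0,\qquad J=Z-K_T,$$
where $\sI$ is the ideal of a finite scheme. So $J$ is nef. Since $K_T$ is nef on the curves contracted by a minimal resolution, so is $Z$, and the negativity lemma gives $Z\le0$.

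If $h^0(J)=1$, then $D_0$ maps to a point lying on all the lines, and $V$ is a cone. Hence $h^0(-K_T)\ge h^0(J)\ge2$.

Two general hyperplanes give sections of $\sE$ whose degeneracy locus is isomorphic to $C$ and has the nef and big class $c_1(\sE)$. By Proposition \ref{pencil}, $T$ is covered by curves which are lines in the Grassmannian. So $V$ is swept out by planes, contradicting Lemma \ref{planes}.

\smallskip
$2)$ \emph{$\dim B=1$.} The anticanonical class of a general fibre is a sum of two ample divisors, so the fibre contains no $(-1)$-curve. Polarized by $H$, it is therefore one of
$$(\PP^2,\sO(1)),\qquad(\PP^1\times\PP^1,\sO(1,1)),\qquad(\PP^2,\sO(2)).$$
Lemma \ref{planes} excludes the first case. In the other two, $C\to B$ has degree $2$ or $4$, so $B$ is not rational. Moreover $D$ is reduced on the general fibre.

A general $T\in\sH$ is ruled over $B$, and the horizontal part of $Z=D|_T\in|-K_T|$ is reduced. Each horizontal component $\sigma$ satisfies
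$$2p_a(\sigma)-2=-(Z-\sigma)\cdot\sigma\le0 .$$
So $B$ and $\sigma$ are smooth elliptic curves, and $\sigma$ is disjoint from $Z-\sigma$. As $C$ has no $g^1_4$, we are in the case $(\PP^2,\sO(2))$.

The vertical part $Z_v$ of $Z$ satisfies $D\cdot Z_v=Z_v^2\le0$, hence it is zero. So $D$ is a prime divisor and $Z\to B$ is an \'etale double cover. The sequence $0\to\omega_T\to\sO_T\to\sO_Z\to0$ shows that $f_*\sO_Z/\sO_B\cong R^1f_*\omega_T\cong\sO_B$. Thus the cover is trivial, and $Z$ consists of two disjoint sections $\sigma$ and $\sigma'$.

The surface $D$ is smooth along $Z$. On $D$, the disjoint curves $\sigma$ and $\sigma'$ have self-intersections $H\cdot\sigma\ge0$ and $H\cdot\sigma'\ge0$. By the Hodge index theorem both vanish, so $K_T\cdot C'=0$.

Resolve the base points of $\sH|_T$, and let $m_j$ be their multiplicities. The strict transform of $C'$ is $C$, and it has self-intersection $\deg V=2g-2$. By adjunction $K_T\cdot C'+\sum m_j=0$. So there are no base points, and $C'=C$.

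Since $f$ has relative Picard number one, $H-2D$ is numerically a multiple of a fibre. Let $F$ be the fibre class of $T$, and put $a=-\sigma^2$, computed on $T$. From $C\cdot\sigma=0$ we get
$$C\equiv2\sigma+2\sigma'+2aF,\qquad C^2=8a,\qquad g=4a+1 .$$
In particular $a\ge3$. View $\mathcal L=\sO_\sigma(-\sigma)$ as a line bundle of degree $a$ on $B$. As $H^1(\mathcal L)=0$, the bundle $\sO_T(\sigma)\otimes f^*\mathcal L$ has $a+1$ independent sections. They cut out a $g^a_{4a}$ on $C$. Since $(a+1)^2>4a+1$, this contradicts \eqref{BN}.

\smallskip
$3)$ \emph{$B$ is a point.} A general $T\in\sH$ is a del Pezzo surface, and $C'\equiv-\alpha K_T$ for some $\alpha>0$. If $\alpha\le3$, then a conic fibration of $T$, or the net of lines if $T=\PP^2$, gives a $g^1_6$ or a $g^2_9$ on $C$. So $\alpha>3$.

Since $X$ has Picard number one, Kawamata--Viehweg vanishing and Serre duality give $H^1(X,G)=0$ for every Weil divisor $G$. So all restriction maps $H^0(X,G)\to H^0(T,G|_T)$ are surjective. In particular $\Cl X\to\Pic T$ is injective, and $\Cl X$ is generated by an ample class $\Theta$. Write $H\sim a\Theta$; then $a\ge\alpha>3$. Unless $T$ is $\PP^2$ or $\PP^1\times\PP^1$, we have $\Theta|_T=-K_T$.

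Let $R$ and $R_T$ be the section rings of $\Theta$ on $X$ and on $T$, and let $h\in R_a$ be the equation of $T$. Then $R/(h)=R_T$. The ring $R_T$ is defined by one relation of degree $6$ if $K_T^2=1$, by one of degree $4$ if $K_T^2=2$, and by relations of degree at most $3$ otherwise.

Suppose all relations have degree less than $a$. Then they hold unchanged for lifts of the generators, so $R=R_T[h]$. Thus $X\setminus T$ is the affine cone over $(T,H|_T)$. The exceptional divisor over its vertex has discrepancy $1/\alpha-1<0$, although $X$ is terminal.

So either $K_T^2=1$ and $a\le6$, or $K_T^2=2$ and $a=4$. Then $|-K_T|$ cuts out a $g^1_a$ or a $g^2_8$ on $C$, a final contradiction.
\end{proof}

\section{The Wahl map and pairs $(S,C)$}\label{pairs}

\begin{thm}\label{main}
Let $C$ be a Brill--Noether general curve of genus $g\ge11$, $g\ne12$. Then $\cork\Phi_C\le1$. Equality holds if and only if the canonical curve is a hyperplane section of a surface which is not a cone, and this surface is unique up to projectivities fixing $C$ pointwise.
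\end{thm}

\begin{proof}
If $\cork\Phi_C\ge2$, let $V$ be the threefold of Theorem \ref{cds}. By openness its general curve section is Brill--Noether general. By Theorem \ref{cone} it has canonical singularities, which contradicts Theorem \ref{fano}. The remaining assertions follow from the first part of Theorem \ref{cds}.
\end{proof}

Let $\mathcal{KC}_g$ be the moduli stack of pairs $(S,C)$ of a K3 surface and a smooth ample curve of genus $g$ on it, and let $c_g\colon\mathcal{KC}_g\to\mathcal M_g$ be the forgetful map.

\begin{cor}\label{torelli}
Let $g\ge11$, $g\ne12$. If a Brill--Noether general curve $C$ of genus $g$ lies on two K3 surfaces $S$ and $S'$, then the identity of $C$ extends to an isomorphism $S\cong S'$. Over the Brill--Noether general locus, the map $c_g$ is injective and unramified.
\end{cor}

\begin{proof}
The surfaces $S$ and $S'$ are the minimal resolutions of their images under $|C|$. These images are not cones, so by Theorem \ref{main} they are projectively equivalent by a map fixing $C$. The kernel of the differential of $c_g$ has dimension $\cork\Phi_C-1$ by \cite[2.6]{CDS}.
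\end{proof}

\begin{cor}
Let $(S,H)$ be a Brill--Noether general K3 surface of genus $g\ge11$, $g\ne12$, with $H$ ample. Then $H^1(S,\Omega^1_S(H))=0$.
\end{cor}

\begin{proof}
A smooth $C\in|H|$ is Brill--Noether general by Theorem \ref{shatova}, and $h^1(T_S(-H))=\cork\Phi_C-1$ by \cite[2.8]{CDS}. Now use Serre duality.
\end{proof}

For Picard rank one this vanishing is due to Totaro \cite{To}.

\begin{rem}
\begin{enumerate}[$1)$]
\item The general curve of genus $11$ has corank one \cite{CLM}. By semicontinuity and Theorem \ref{main}, every Brill--Noether general curve of genus $11$ has exactly one surface extension other than the cone.
\item General du Val curves are Brill--Noether general, and they are hyperplane sections of rational surfaces \cite{ABFS}. So their Wahl map has corank one also in every even genus $g\ge14$, a case not covered by \cite{AB}.
\end{enumerate}
\end{rem}

We have not determined whether the corank can exceed two for a Brill--Noether general curve of genus $12$.

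\end{document}
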